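\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Spectral gaps without largeness or genericity]
{On the spectral gaps of multi-frequency quasi-periodic operators without largeness or genericity}
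\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on $\Z$ whose potential is a trigonometric polynomial on $\T^d$ sampled along a shift. Unless the polynomial is a function of a single linear form, we show that for almost every frequency the spectrum is locally a finite union of intervals wherever the Lyapunov exponent is positive. In the excluded case it is known to be a Cantor set. No largeness or genericity of the potential is assumed. In particular, adding a second cosine with any nonzero amplitude to the supercritical almost Mathieu operator leaves only finitely many gaps. The main step is a rigidity theorem: the set of phases that carry a bounded solution at a given energy contains no flat piece.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chulaevsky and Sinai \cite{CS} predicted that a second frequency changes the nature of the spectrum of a localized quasi-periodic operator. With one frequency, resonances open a dense set of gaps. With two, the resonances should fail to cut through an entire level set of an eigenvalue, and the spectrum should be made of intervals.

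The first half of this picture is established non-perturbatively. The almost Mathieu operator has Cantor spectrum \cite{Pui,AJ}. For every analytic potential on $\T$ and almost every frequency, the spectrum is nowhere dense in the regime of positive Lyapunov exponent \cite{GS11}; see also \cite{HSY}.

For several frequencies, localization was proved in \cite{BG,Bou05}. Goldstein, Schlag and Voda \cite{GSV16} obtained finite volume localization and homogeneity of the spectrum, assuming only positivity of the Lyapunov exponent. In \cite{GSV19} they proved that the spectrum of $\lambda V$ is one interval if $V$ satisfies certain transversality conditions and $\lambda\ge\lambda_0(V)$. The genericity of these conditions is studied in \cite{Pia}. The induction in \cite{GSV19} is non-perturbative, but it needs non-degenerate level sets at an initial scale, and these are supplied by large coupling. For $V=\cos2\pi x_1+s\cos2\pi x_2$ the result applies when $s\ne0,\pm1$, with a threshold that diverges as $s$ approaches these values. Outside the perturbative range there are the numerical experiments of Puig and Sim\'o \cite{PS}, which suggest finite unions of intervals at intermediate coupling. At small coupling gaps are known to occur \cite{Bou02}.

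Some condition on the potential is needed, because $V(x)=v(k\cdot x)$ is a one-frequency potential. We prove that among trigonometric polynomials this is the only obstruction, throughout the regime of positive Lyapunov exponent.

To explain the difficulty we fix some notation. Let $d\ge2$, $\T=\R/\Z$, $e(t)=e^{2\pi it}$, and let $V(x)=\sum_{k\in\cK}\hat V(k)e(k\cdot x)$ be a real trigonometric polynomial, with $\hat V(k)\neq0$ on $\cK\subset\Z^d$. We call $V$ \emph{multi-frequency} if $\cK$ is not contained in a line through the origin. Consider
\begin{equation}\label{eq:H}
[H(x,\omega)\psi](n)=-\psi(n+1)-\psi(n-1)+V(x+n\omega)\psi(n).
\end{equation}
For Diophantine $\omega$ the spectrum does not depend on $x$, and we denote it by $\cS_\omega$. The transfer matrices are
\[
M_{(m,n]}(x,E)=\prod_{j=n}^{m+1}\begin{bmatrix}V(x+j\omega)-E&-1\\1&0\end{bmatrix},\qquad
M_n=M_{(0,n]},\quad M_{-n}=M_{(-n,0]}^{-1},
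\]
and $L(\omega,E)$ is the Lyapunov exponent. Put
\begin{equation}\label{eq:g}
g_\ell(x,E)=\min_{u\in\R^2,\ \|u\|=1}\ \max_{|j|\le\ell}\|M_j(x,E)u\|.
\end{equation}
The set where $g_\ell(\cdot,E)$ is bounded plays the role of the level set of an eigenvalue at scale $\ell$. It is a thin neighborhood of a hypersurface. A gap can open at $E$ if this hypersurface shares a whole piece with its translate by some $n\omega$. If the hypersurface is curved, the translations for which this happens at some energy form a set of small measure, and the frequency can be chosen to avoid them. If it is flat, they need not. The problem is to exclude flat pieces at every energy, when nothing is known about the shape of the level sets.

We now state the results.

\begin{thmx}\label{thm:A}
Let $V$ be a multi-frequency trigonometric polynomial. For almost every $\omega\in\T^d$ and every $\gamma>0$ there is $\delta_0>0$ such that each connected component of $\cS_\omega$ containing an energy with $L(\omega,E)\ge\gamma$ has length at least $\delta_0$. In particular, if $L(\omega,\cdot)>0$ on $\cS_\omega$, then $\cS_\omega$ is a finite union of non-degenerate intervals.
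\end{thmx}

Together with \cite{GS11} this is a dichotomy for non-constant trigonometric polynomials and almost every $\omega$. Where $L>0$, the spectrum is nowhere dense if $V$ is a function of one linear form, and is locally a finite union of intervals otherwise. Herman's bound turns it into a statement about explicit operators.

\begin{thmx}\label{thm:B}
Let $V$ be a multi-frequency trigonometric polynomial with $|\hat V(k)|>1$ at some vertex $k$ of the convex hull of $\cK$. Then $\cS_\omega$ is a finite union of non-degenerate intervals for almost every $\omega$. This applies to
\[
V(x)=\lambda_1\cos2\pi x_1+\dots+\lambda_d\cos2\pi x_d\qquad\text{whenever }|\lambda_1|>2,\ \lambda_2\ne0.
\]
\end{thmx}

One cannot replace ``finite union'' by ``one interval''. Any finite collection of gaps of the almost Mathieu operator survives a sufficiently small perturbation. The rigidity theorem behind these results is the following.

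\begin{thmx}\label{thm:C}
Let $V$ be a multi-frequency trigonometric polynomial. For almost every $\omega$ there is $\beta>0$ with the following property. If $\gamma>0$, $\ell\ge\ell_0(V,\omega,\gamma)$, $|E|\le\|V\|_\infty+3$ and $L(\omega,E)\ge\gamma$, then the set $\{x\in\R^d:g_\ell(x,E)\le10\}$ contains no flat $(d-1)$-dimensional disk of radius $\exp(-\ell^\beta)$.
\end{thmx}

Along a segment in such a disk, the transfer matrix is exponentially smaller than the Lyapunov exponent predicts. Subharmonicity spreads this deficiency along the complexified line, but weakens it. The Avalanche Principle then restores its full strength at a smaller scale. By alternating the two steps we carry the deficiency far into the complex domain, where the leading Fourier modes of $V$ dominate and no deficiency is possible.

Several ingredients have earlier sources. The alternation just described resembles the quasi-analyticity arguments of Bernstein and Gonchar \cite{Gon}. The use of large imaginary phases goes back to Herman \cite{Her}; see also \cite{Avi}. The elimination of multiple resonances is due to Bourgain \cite{Bou07}, and was used to select good scales in \cite{GSV16}. Controlling the intersections of a level set with arbitrary translates is an idea of \cite{GSV19}; see also \cite{Kru}. Tracking the angle between contracted directions is in the spirit of \cite{You,WZ}.

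Unlike \cite{GSV19}, our argument removes a null set of Diophantine frequencies, and it gives no explicit bound on the number of gaps. We do not know whether Theorem~\ref{thm:C} holds for all analytic potentials that are not functions of one linear form.

\section{Basic Tools}

Fix $a,\gamma>0$ and $b=d+1$. We consider $\omega$ in the set $\T^d(a,b)$ defined by $\|k\cdot\omega\|\ge a|k|^{-b}$ for $k\ne0$, and energies in
\[
J=\{E\in\R:|E|\le\|V\|_\infty+3,\ L(\omega,E)\ge2\gamma\}.
\]
This set is compact by upper semicontinuity of $L$. It suffices to treat countably many pairs $a,\gamma$. Constants $c,C$ may depend on $V,a,\gamma,d$, and ``large'' may also depend on $\omega$. Everything is uniform in $E\in J$. We omit integer parts where they play no role.

\subsection{Large Deviations Estimates}
For $y\in\R^d$ let
\[
L(y,E)=\lim_{n\to\infty}\frac1n\int_{\T^d}\log\|M_n(x+iy,E)\|\,dx .
\]
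Here and below $\omega$ is suppressed. This function is convex and even in $y$, and is at most $C(1+|y|)$. Hence it is Lipschitz on all of $\R^d$, and $L(y,E)\ge2\gamma$ for $E\in J$.

The next theorem combines Theorem 2.2 and Propositions 2.5, 2.9, 2.13 of \cite{GSV16}, which hold for complex phases as noted there. See also \cite{BG,GS01}.

\begin{theorem}\label{thm:LDT}
There are $\sigma,\tau\in(0,1)$, depending only on $a,b,d$, such that for $E\in J$, $|y|\le S$ and $n\ge n_0(V,a,\gamma,S)$,
\begin{gather}
\mes\{x\in\T^d:\log\|M_n(x+iy,E)\|<nL(y,E)-n^{1-\tau}\}<\exp(-n^\sigma),\label{eq:LDT}\\
\sup_{x\in\T^d}\log\|M_n(x+iy,E)\|\le nL(y,E)+n^{1-\tau}.\label{eq:upper}
\end{gather}
Moreover, $L(0,\cdot)$ is continuous at each energy where it is positive.
\end{theorem}

\subsection{The Avalanche Principle and Cartan's Estimate}
We refer to the following as (AP).

\begin{prop}[{\cite[Prop.~2.2]{GS01}}]
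Let $X_1,\dots,X_n\in SL(2,\C)$. Suppose that $\|X_j\|\ge\Lambda>n$ and $\|X_{j+1}X_j\|>\Lambda^{-1/2}\|X_{j+1}\|\|X_j\|$ for all $j$. Then
\[
\Bigl|\log\|X_n\cdots X_1\|+\sum_{j=2}^{n-1}\log\|X_j\|-\sum_{j=1}^{n-1}\log\|X_{j+1}X_j\|\Bigr|\le Cn/\Lambda .
\]
\end{prop}

We need only a weak form of Cartan's estimate \cite[Lecture 11]{Lev}. Let $\cD(s,r)$ denote a closed disk in $\C$.

\begin{lemma}\label{lem:Cartan}
Let $u\le0$ be subharmonic on $\cD(s_0,4r)$, with $u(s_1)\ge-m$ for some $s_1\in\cD(s_0,r)$. Then $u\ge-Cm$ on at least nine tenths of the segment $s_0+[-r,r]$, where $C$ is absolute.
\end{lemma}

\subsection{Semialgebraic Sets}
A semialgebraic set has degree at most $D$ if the number of polynomials defining it, times their largest degree, is at most $D$. In this subsection all sets lie in a fixed bounded box, and exponents $C$ depend only on the number of variables.

A set defined from sets of degree $D$ by a first order formula of fixed length has degree at most $D^C$; see \cite{BPR} and \cite[Ch.~9]{Bou05}. We use this without further comment. A set of degree $D$ meets each line in at most $D^C$ intervals. Consequently
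\begin{equation}\label{eq:cube}
\text{a set of degree $D$ containing no cube of side $r$ has measure at most $D^Cr$.}
\end{equation}
Indeed, keeping only the points $p$ for which $p+[0,r]e_i$ lies in the set removes measure at most $D^Cr$, and we can do this for each coordinate in turn. All our cubes are closed and parallel to the axes.

\begin{lemma}[{\cite[Lem.~1.18]{Bou07}}]\label{lem:B1}
Let $\cA\subset[0,1]^d\times[0,1]^r$ have degree $D$, and suppose all its sections $\cA(t)\subset[0,1]^d$ have measure less than $\eta$. Then the set of $(h_1,\dots,h_{2^r})$ whose entries lie in a common section has measure at most $D^C\eta^c$, where $c=c(d,r)>0$.
\end{lemma}

\begin{lemma}[{\cite[Lem.~1.20]{Bou07}}]\label{lem:B2}
Let $\cA\subset[0,1]^{d(q+1)}$ have degree $D$ and measure less than $\eta$. Let $\cN_1,\dots,\cN_q\subset\Z$ be finite sets such that $|n_i|>(D|n_{i-1}|)^C$ and $|n_q|^C<1/\eta$ whenever $n_i\in\cN_i$. Then
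\[
\mes\{\omega:(\omega,n_1\omega,\dots,n_q\omega)\in\cA\ (\mathrm{mod}\ 1)\text{ for some }n_i\in\cN_i\}\le D^C/\min_{n\in\cN_1}|n| .
\]
\end{lemma}

\begin{lemma}\label{lem:select}
Let $\rho>0$ be small. Let $\cA\subset\R^k\times\R$ have degree at most $1/\rho$, and suppose its projection to $\R^k$ has measure at least $\rho$. Then $\cA$ contains the graph of a function $\varphi$ on a cube of side $\rho^C$, such that $\varphi$ is semialgebraic of degree at most $\rho^{-C}$ and $\|\varphi\|_{C^2}\le\rho^{-C}$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the midpoint of the first component of the fiber. It is semialgebraic of degree at most $\rho^{-C}$, and is $C^2$ off a null set of degree at most $\rho^{-C}$. On each coordinate line it has at most $\rho^{-C}$ intervals of monotonicity, so $\|\nabla\varphi\|_{L^1}\le\rho^{-C}$. Thus $|\nabla\varphi|\le\rho^{-C}$ off a set of measure $\rho/4$. Apply the same argument to the first derivatives, restricted to the remaining set. We are left with a semialgebraic set of measure at least $\rho/2$ on which both derivatives are bounded by $\rho^{-C}$. Now use \eqref{eq:cube}.
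\end{proof}

At scale $\ell$ we replace $V$ by its Taylor polynomial of degree $\ell^2$, which is within $e^{-\ell^2}$ of $V$ for $|z|\le\ell^{3/2}$. The resulting $\tilde M_{(-\ell,\ell]}$ and $\tilde g_\ell$ are semialgebraic of degree $\ell^C$ in the phase, frequency and energy. On bounded sets they differ from $M_{(-\ell,\ell]}$ and $g_\ell$ by less than $1$ when $\ell$ is large.

\subsection{Staircases}
The \emph{staircase} from $p$ to $p'$ is the path that changes the $d$ coordinates one after another. Let $\pi_i$ be the projection along the $i$-th axis. Suppose $p,p'$ are independent and uniformly distributed in two cubes of side $r$ inside a unit cube. The line carrying the $i$-th segment then has its $\pi_i$-image uniformly distributed in a cube of side $r$. So for a Borel set $X$,
\begin{equation}\label{eq:stair}
\begin{gathered}
\mathbb P(\text{the staircase meets }X)\le r^{1-d}\sum_i\mes(\pi_iX),\\
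\mathbb E(\text{length of the staircase inside }X)\le d\,r^{1-d}\mes(X).
\end{gathered}
\end{equation}

\subsection{Bounded Solutions and Contracted Directions}
In this subsection the phases are real. Fix a large $C_1$ such that $\|M_j\|\le e^{C_1|j|/3}$ and $M_j$ is $e^{C_1|j|}$-Lipschitz in $(x,E)$. Then $g_\ell$ is $e^{C_1\ell}$-Lipschitz. It is also non-decreasing in $\ell$.

By \cite{Joh}, $E\in\cS_\omega$ if and only if $H(x,\omega)\psi=E\psi$ has a nonzero bounded solution for some $x$. By translation and compactness, each of the following is therefore equivalent to $E\in\cS_\omega$:
\begin{equation}\label{eq:Johnson}
\min_xg_\ell(x,E)=1\text{ for all }\ell;\qquad
\text{some $x$ has }g_\ell(x,E)=1\text{ for all }\ell .
\end{equation}

Suppose $g_n(x,E)\le10$, with minimizing vector $u$. Writing $M_{(-n,n]}=M_nM_{-n}^{-1}$ in the basis $u,u^\perp$ gives $\|M_{(-n,n]}\|\le10(\|M_n\|+\|M_{-n}\|)$. By \eqref{eq:upper}, for large $n$,
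\begin{equation}\label{eq:def}
g_n(x,E)\le10\quad\Longrightarrow\quad\log\|M_{(-n,n]}(x,E)\|\le2nL(0,E)-\gamma n .
\end{equation}
In particular, by \eqref{eq:LDT},
\begin{equation}\label{eq:thin}
\mes\{x\in\T^d:g_n(x,E)\le10\}<\exp(-n^\sigma).
\end{equation}

\begin{defi}
The pair $(x,E)$ is \emph{free on} $[N_0,N]$ if $g_{|m|^{1/4}}(x+m\omega,E)>2$ for all $N_0\le|m|\le N$. We always take $N_0$ large and write $N_1=N_0^2$.
\end{defi}

\begin{lemma}\label{lem:free}
Let $(x,E)$ be free on $[N_0,N]$. Let $n\le N$, and let $u^\pm$ be unit vectors with $\|M_{\pm n}u^\pm\|\le1$.

\noindent{\normalfont(a)} We have $\|M_{\pm m}u^\pm\|\le e^{-\sqrt m}$ for $N_1\le m\le n/2$.

\noindent{\normalfont(b)} If $N_1\le\ell\le n/4$ and $|\det(u^+,u^-)|\le e^{-C_1\ell}$, then $g_\ell(x+m\omega,E)=1$ for some $|m|\le N_1$.
\end{lemma}

\begin{proof}
(a) Put $w_j=\|M_ju^+\|$. From any $j\in[N_0,n]$ we can step a distance at most $j^{1/4}$ to a site where $w$ is more than twice as large. Start at $m$ and continue until $[N_0,n]$ is left. Leaving on the left takes at least $(m-N_0)/(2m)^{1/4}$ steps, and ends at a site where $w\le e^{C_1N_0}$. Leaving on the right takes at least $n^{3/4}/2$ steps, and ends at a site where $w\le\exp(C_1n^{1/4})$. Either way $w_m\le e^{-\sqrt m}$. The argument for $u^-$ is the same.

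(b) By (a) and the closeness of $u^+$ to $\pm u^-$, we have $w_m<1=w_0$ for $N_1\le|m|\le2\ell$. So the maximum of $w$ over $[-2\ell,2\ell]$ is attained at some $|m|\le N_1$.
\end{proof}

Let $(x,E)$ be free on $[N_0,N]$, with $N\ge4N_1$. Part (a) with $n=N$ shows that $\|M_{\pm N/2}\|>1$. So the direction $u_N^\pm(x,E)\in\R/\pi\Z$ most contracted by $M_{\pm N/2}$ is well defined and continuous. We use the same symbol for a unit vector in this direction, and set
\[
\theta_N=u_N^--u_N^+\in\R/\pi\Z .
\]
Part (a) with $n=N/2$ applies to $u^\pm_N$. Suppose also that $(x',E')$ is free on $[N_0,N']$, where $N'\ge N$. Since $M_{\pm m}$ preserves determinants, for $N_1\le m\le N/4$ we get
\begin{equation}\label{eq:cont}
\dist\bigl(u^\pm_N(x,E),u^\pm_{N'}(x',E')\bigr)\le2e^{-2\sqrt m}+e^{C_1m}(|x-x'|+|E-E'|).
\end{equation}

\section{Elimination of Multiple Resonances}

We call $z=x+iy$ \emph{$\ell$-resonant} at $E$ if
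\[
\log\|M_{(-\ell,\ell]}(z,E)\|<2\ell L(y,E)-4\ell^{1-\tau}.
\]
The following is a version of \cite[Prop.~4.7]{GSV16} that is uniform over complex phases. Put $q=2^{2d+2}$.

\begin{prop}\label{prop:multi}
There is $B_0=B_0(d)\ge4$ such that the following holds for almost every $\omega\in\T^d(a,b)$. Let $B\ge B_0$, $P$ and $S$ be positive integers, let $\ell$ be large depending on them, and put $T_i=\ell^{B^{2i-1}}$ for $1\le i\le P$. Let $E\in J$ and $z=x+iy$ with $|y|\le S$. Call $i$ \emph{good for} $z$ if $z+j\omega$ is not $\ell$-resonant for any $T_i\le|j|\le T_i^B$. Then fewer than $q$ indices fail to be good. If $i$ is good, then
\begin{equation}\label{eq:growth}
\log\|M_{\pm n}(z,E)\|\ge nL(y,E)-C_S\,n\ell^{-\tau}\qquad\text{for }T_i^2\le n\le T_i^B .
\end{equation}
\end{prop}

\begin{proof}
Let $t=(x,y,E,\Theta)$ range over a box in $\R^{2d+2}$, with $0\le\Theta\le e^{C_S\ell}$, and rescale the box to the unit cube. For any $\omega\in[0,1]^d$ put
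\[
\cA_\omega(t)=\{h\in[0,1]^d:\|\tilde M_{(-\ell,\ell]}(x+h+iy,E)\|<\Theta\}
\]
if this set contains no cube of side $\exp(-\ell^\sigma/d)$, and put $\cA_\omega(t)=\emptyset$ otherwise. Let $\cA$ be the set of $(\omega,h_1,\dots,h_q)$ such that all $h_i$ lie in a common $\cA_\omega(t)$. It has degree $\ell^C$. By \eqref{eq:cube}, Lemma~\ref{lem:B1} and Fubini's theorem, its measure is at most $\exp(-c\ell^\sigma)$.

Apply Lemma~\ref{lem:B2} to each choice of $q$ of the sets $\{T_i\le|j|\le T_i^B\}$. If $B_0$ is large, the exceptional frequencies have total measure $O_P(\ell^{-2})$. By the Borel--Cantelli lemma, almost every $\omega$ is exceptional for only finitely many $\ell$.

Now let $\omega\in\T^d(a,b)$ and $E\in J$, and take $\Theta=\exp(2\ell L(y,E)-3\ell^{1-\tau})$. By \eqref{eq:LDT}, $\cA_\omega(t)$ has not been replaced by the empty set. It contains every $h$ for which $z+h$ is $\ell$-resonant. This proves the first assertion.

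If $i$ is good, divide $(T_i,n]$ into blocks of length $\ell$ and a shorter remainder. By non-resonance and \eqref{eq:upper}, the logarithms of the norms are $\ell L+O(\ell^{1-\tau})$ for single blocks and $2\ell L+O(\ell^{1-\tau})$ for adjacent pairs. So (AP) applies with $\Lambda=e^{\gamma\ell}$. The omitted sites cost at most $C_ST_i\le C_Sn/\ell$. This gives \eqref{eq:growth} for $M_n$, and the proof for $M_{-n}$ is the same.
\end{proof}

\section{Absence of Flat Pieces: Proof of Theorem C}

In this section $\omega$ satisfies Proposition~\ref{prop:multi}. Given $x\in\R^d$, a unit vector $v\in\R^d$ and $E\in J$, we work on the complex line $x+sv$, $s\in\C$. Write $L(s)=L((\Im s)v,E)$, and define the \emph{deficiencies}
\begin{align*}
\Delta_n(s)&=2nL(s)-\log\|M_{(-n,n]}(x+sv,E)\|,\\
\Delta_n'(s)&=\max_\pm\bigl(nL(s)-\log\|M_{\pm n}(x+sv,E)\|\bigr).
\end{align*}
We say that $\mathbf D(s_0,r,n)$ holds if $\Delta_n\ge\gamma n/4$ on at least half of the segment $s_0+[-r,r]$.

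\subsection{Propagation of the Deficiency}

\begin{lemma}\label{lem:prop}
There is an integer $\kappa_*=\kappa_*(V,\gamma)$ with the following property. Let $\kappa\ge\kappa_*$ be an integer, $R=\kappa^{-4}$, $e^{-\kappa}\le r\le R$ and $|\Im s_0|\le S$. Assume that $n^{-\tau}\le R$, that $n/\kappa^2$ is large depending on $S$, and that $\mathbf D(s_0,r,n)$ holds.

\noindent{\normalfont(a)} We have $\Delta_n\ge cn/\kappa$ on $\cD(s_0,2R)$.

\noindent{\normalfont(b)} If $n=\kappa^2n'$, $s\in\cD(s_0,2R)$ and $\Delta_n'(s)\le n\kappa^{-3}$, then $\Delta_{n'}(s)\ge\gamma n'/4$.
\end{lemma}

It will be important that $\kappa_*$ does not depend on $S$.

\begin{proof}
(a) Since $L(s)$ is globally Lipschitz, \eqref{eq:upper} shows that
\[
u(s)=\log\|M_{(-n,n]}(x+sv,E)\|-2nL(s_0)-CnR
\]
is non-positive on $\cD(s_0,4R)$ for a suitable $C=C(V)$. It is subharmonic, and on this disk $-\Delta_n-2CnR\le u\le-\Delta_n$. By Lemma~\ref{lem:Cartan} and $\mathbf D(s_0,r,n)$, we have $u\le-cn$ on $\cD(s_0,r)$. The three circles theorem then gives
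\[
u\le-cn\frac{\log2}{\log(4R/r)}\le-\frac{c'n}{\kappa}\qquad\text{on }\cD(s_0,2R).
\]
As $R=\kappa^{-4}$, (a) follows.

(b) Factor $M_{(-n,n]}=X_4X_3X_2X_1$ by cutting at $-n'$, $0$ and $n'$. By the hypothesis on $\Delta_n'(s)$ and \eqref{eq:upper}, each of $X_1,\dots,X_4$, $X_2X_1$, $X_4X_3$ has logarithmic norm within $2n'/\kappa$ of $L(s)$ times its length.

Suppose that $\Delta_{n'}(s)<\gamma n'/4$. Then the hypotheses of (AP) hold with $\Lambda=e^{\gamma n'}$, also for the middle product $X_3X_2=M_{(-n',n']}$. Hence
\[
\Delta_n(s)\le\Delta_{n'}(s)+Cn'/\kappa+1\le\gamma n\kappa^{-2}.
\]
This contradicts (a) if $\kappa_*$ is large.
\end{proof}

\subsection{Descent to Smaller Scales}
For fixed $v$ and $E$, we say that $\mathbf F(\ell,r)$ holds if there is $x\in\R^d$ with $g_\ell(x+sv,E)\le10$ for all $s\in[-r,r]$. This property persists when $\ell$ or $r$ is decreased, and it is closed in $(v,E)$. By \eqref{eq:def}, it implies $\mathbf D(0,r,n)$ for all large $n\le\ell$.

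\begin{lemma}\label{lem:descent}
There are $\beta,c_2,C_2>0$, depending only on $a,b,d$, and $\ell_*$, independent of $v$ and $E\in J$, such that
\[
\mathbf F(\ell,\exp(-\ell^\beta))\quad\Longrightarrow\quad\mathbf F(k,k^{-C_2})\ \text{ for all }\ell_*\le k\le\ell^{c_2}.
\]
\end{lemma}

\begin{proof}
Let $\beta=\tau B_0^{-2q}/10$, $\kappa=\lceil\ell^\beta\rceil$ and $R=\kappa^{-4}$, and let $x$ be as in $\mathbf F$. Apply Proposition~\ref{prop:multi} to $x$ at the scale $\lceil\kappa^{5/\tau}\rceil$, with $B=B_0$ and $P=q$. We obtain $n$ with $\kappa^{5/\tau}\le n\le\ell$ and $\Delta_n'(0)\le nR$.

The two functions $\log\|M_{\pm n}(x+sv)\|-nL(0)-CnR$ are subharmonic and non-positive on $\cD(0,4R)$, and are at least $-C'nR$ at $0$. By Lemma~\ref{lem:Cartan}, $\Delta_n'(s)\le C''nR$ on at least half of $[-R,R]$. Fix such an $s$, and put $k=\lfloor n^{1/40}\rfloor$. We claim that
\begin{equation}\label{eq:site}
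g_k(x+sv+m\omega,E)\le2\quad\text{for some }|m|\le n .
\end{equation}

If not, then $(x+sv,E)$ is free on $[N_0,n]$ with $N_0=k^4$. Let $u^\pm$ be the unit vectors most contracted by $M_{\pm n}$. Testing $M_{(-n,n]}$ on $M_{-n}u^-$ gives
\[
\|M_{(-n,n]}\|\ge\|M_n\|\,\|M_{-n}\|\,|\det(u^+,u^-)| .
\]
So by Lemma~\ref{lem:prop}(a),
\[
-\log|\det(u^+,u^-)|\ge\Delta_n(s)-2\Delta_n'(s)\ge cn^{4/5}\ge C_1N_1 .
\]
Lemma~\ref{lem:free}(b), at the scale $N_1\ge k$, now gives \eqref{eq:site} after all.

One value of $m$ works in \eqref{eq:site} for a set of $s$ of measure at least $R/(2n+1)$. For this $m$, the set where $\tilde g_k\le3$ consists of at most $k^C$ intervals. One of them has length at least $k^{-C}$, and $g_k\le4$ on it. Thus $\mathbf F(k,k^{-C})$ holds for some $k\in[\ell^{c_2},\ell^{1/40}]$.

For large $k$ this implies $\mathbf F(k,\exp(-k^\beta))$, so we can iterate down to a fixed scale. The scales between two successive values of $k$ are covered by monotonicity, with $C_2=C/c_2$.
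\end{proof}

\subsection{Large Imaginary Phases}

\begin{lemma}\label{lem:Herman}
For almost every $\omega$, each hyperplane through $0$ in $\R^d$ contains a unit vector $v$ such that, for some $T\ge1$,
\begin{equation}\label{eq:Herman}
\limsup_{S\to+\infty}\ \limsup_{n\to\infty}\ \sup_{x\in\R^d,\,E\in J}\ \frac1n\int_0^T\Delta_n(t+iS)\,dt\le0 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $v$ in the hyperplane so that, for $k,k'\in\cK\cup\{0\}$, we have $k\cdot v=k'\cdot v$ only when $k-k'$ is normal to the hyperplane. If the hyperplane has an integer normal, we can and do take $v$ proportional to an integer vector. Since $V$ is multi-frequency and $\cK=-\cK$, the number $\mu=\max_{k\in\cK}(-k\cdot v)$ is positive. Let $V_*$ be the sum of the terms of $V$ with $k\cdot v=-\mu$. Uniformly in $x$ and $E$,
\[
V(x+iSv)-E=e^{2\pi\mu S}\bigl(V_*(x)+o(1)\bigr)\qquad\text{as }S\to+\infty .
\]
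Bounding a product by the norms of its factors, we get
\begin{equation}\label{eq:Lup}
L(iS)\le2\pi\mu S+\int_{\T^d}\log|V_*|\,dx+o(1).
\end{equation}
The Dirichlet determinant $f=\det(H_{(-n,n]}(x+sv,\omega)-E)$ is an entry of $M_{(-n,n]}$. So we need a matching lower bound for the mean of $\log|f|$. If $V_*$ is a monomial, it follows for large $S$ from $|f|\ge\prod_j(|V(x+sv+j\omega)-E|-1)$, and we take $T=1$.

Otherwise $V_*(x)=e(k_0\cdot x)\,p(\nu\cdot x)$. Here $\nu$ is a primitive integer normal, $k_0$ is not parallel to $\nu$, and $p$ is a trigonometric polynomial in one variable. Put $\xi=\nu\cdot\omega$. For almost every $\omega$ there is $c>0$ such that all real zeros $t,t'$ of $p$, equal or not, satisfy
\begin{gather}
\|t-t'-j\xi\|\ge cj^{-2}\qquad(j\ne0),\label{eq:z1}\\
e(k_0\cdot\omega)\,p(t+\xi)+e(-k_0\cdot\omega)\,p(t-\xi)\ne0 .\label{eq:z2}
\end{gather}
This is because $(\xi,k_0\cdot\omega)$ is uniformly distributed on $\T^2$. There are countably many pairs $(\nu,k_0)$, so one null set serves for all hyperplanes.

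Take $T\ge1$ with $Tv\in\Z^d$, and put $\zeta=e(-s/T)$ and $D=T\mu$. Then
\[
U_j(\zeta):=V(x+sv+j\omega)-E=\alpha_j\zeta^D+\dots+\overline{\alpha_j}\,\zeta^{-D},\qquad\alpha_j=V_*(x+j\omega).
\]
Let $j_0\in(-n,n]$ be a site where $\nu\cdot(x+j\omega)$ is closest to the real zeros of $p$; if there are none, take any site. By \eqref{eq:z1}, $|\alpha_j|\ge n^{-C}$ at the other sites. The function $\max(\log|p|,-C\log n)$ has variation $O(\log n)$, and $j\xi$ has polynomially small discrepancy. So Koksma's inequality gives, uniformly in $x$,
\begin{equation}\label{eq:Koksma}
\sum_{j\ne j_0}\log|\alpha_j|\ge2n\int_{\T^d}\log|V_*|\,dx-o(n).
\end{equation}

It remains to deal with $\alpha_{j_0}$, which may vanish. Let $f^\pm$ be the Dirichlet determinants on the two sides of $j_0$. Let $\varrho=n^{C'}$ with $C'$ large. For $|\zeta|\ge\varrho$ and $j\ne j_0$ we have $|U_j|\ge n^2$ and $U_j=\alpha_j\zeta^D(1+O(n^{-2}))$. Hence, in this region,
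\[
f^-f^+=(1+O(1/n))\prod_{j\ne j_0}\alpha_j\zeta^D,\qquad f=f^-f^+W,\qquad W=U_{j_0}-m^--m^+ .
\]
Here $m^\pm=1/(U_{j_0\pm1}-1/(U_{j_0\pm2}-\cdots))$ is a finite continued fraction, which is absent if $j_0\pm1\notin(-n,n]$. It is bounded by $1$ for $|\zeta|\ge\varrho$, and its expansion at infinity begins with $\alpha_{j_0\pm1}^{-1}\zeta^{-D}$. So the coefficients of $\zeta^D$ and $\zeta^{-D}$ in $W$ are
\[
\alpha_{j_0}\qquad\text{and}\qquad\overline{\alpha_{j_0}}-\alpha_{j_0+1}^{-1}-\alpha_{j_0-1}^{-1},
\]
with one reciprocal possibly absent. If $\alpha_{j_0}$ is small, then $\nu\cdot(x+j_0\omega)$ is near a zero of $p$, and by \eqref{eq:z2} the second coefficient is bounded away from zero. Thus one of the two always has modulus at least $c$.

The function $W\zeta^{-D}$ is holomorphic and bounded by $C$ on $\varrho\le|\zeta|\le\infty$. By Cauchy's estimate, its maximum on $|\zeta|=2\varrho$ is at least $c\varrho^{-2D}$. By Poisson's inequality, the mean of $\log|W\zeta^{-D}|$ over $|\zeta|=\varrho$ is therefore at least $-C\log n$. With \eqref{eq:Koksma}, the mean of $\log|f\zeta^{-2nD}|$ over this circle is at least $2n\int\log|V_*|-o(n)$.

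Finally, $f\zeta^{-2nD}$ is a polynomial in $1/\zeta$. So the mean can only increase when we pass to the smaller circle $|\zeta|=e^{2\pi S/T}$. Therefore
\[
\frac1T\int_0^T\log|f|\big|_{s=t+iS}\,dt\ge2n\Bigl(2\pi\mu S+\int_{\T^d}\log|V_*|\,dx\Bigr)-o(n).
\]
Together with \eqref{eq:Lup}, this proves \eqref{eq:Herman}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\beta$ be as in Lemma~\ref{lem:descent}. Since $\gamma$ is arbitrary, it suffices to consider $E\in J$. Suppose there are flat disks at scales $\ell_j\to\infty$ and energies $E_j\in J$. Passing to a subsequence, we may assume that $E_j\to E\in J$ and that the normals converge. Choose $v$ in the limiting hyperplane by Lemma~\ref{lem:Herman}, and choose unit vectors $v_j\to v$ parallel to the disks. Apply Lemma~\ref{lem:descent} to $(v_j,E_j)$ and let $j\to\infty$. We conclude that $\mathbf F(\ell,\ell^{-C_2})$ holds for the pair $(v,E)$ and \emph{all} $\ell\ge\ell_*$.

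Let $R_*=\kappa_*^{-4}$, and fix $S=m_*R_*$ with $m_*$ a positive integer. Let $\ell$ be large, and let $x$ be as in $\mathbf F(\ell,\ell^{-C_2})$. Apply Proposition~\ref{prop:multi} with $B=B_0$ and $P=2q(m_*+1)$, at the scale $\ell'=\lfloor\ell^{B^{-2P}}\rfloor$. Consider the segments
\[
I_m=imR_*+[-R_*,R_*],\qquad1\le m\le m_* .
\]
For each of them, fewer than $2q$ indices fail to be good for $x+sv$ on more than half of the segment. So there is one index $i_0$ that is good for $x$ and for at least half of every $I_m$.

Define $\kappa_0=\lceil C_2\log\ell\rceil$ and $\kappa_{j+1}=\max(\kappa_*,\lceil4\log\kappa_j\rceil)$, and stop at the first term equal to $\kappa_*$. For large $\ell$,
\[
\Pi:=\kappa_*^{2m_*}\prod_j\kappa_j^2\le(\log\ell)^3 .
\]
Choose a multiple $n_0$ of $\Pi$ in $[T_{i_0}^B/2,T_{i_0}^B]$. For all $n\in[n_0/\Pi,n_0]$, the bound \eqref{eq:growth} gives $\Delta_n'\le n\kappa_0^{-4}$ at $s=0$ and on half of each $I_m$. Also $n^{-\tau}\le\kappa_0^{-4}$. As in the proof of Lemma~\ref{lem:descent}, the bound at $0$ and Lemma~\ref{lem:Cartan} imply that
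\[
\Delta'_n\le Cn\kappa_j^{-4}\le n\kappa_j^{-3}\quad\text{on half of }[-\kappa_j^{-4},\kappa_j^{-4}],
\]
provided $\kappa_*(V,\gamma)$ was chosen large enough.

We now apply Lemma~\ref{lem:prop}(b) repeatedly, starting from $\mathbf D(0,\ell^{-C_2},n_0)$. The step with $\kappa_j$ divides the scale by $\kappa_j^2$ and enlarges the radius to $\kappa_j^{-4}\ge e^{-\kappa_{j+1}}$. After these steps the radius is $R_*$. Then $m_*$ further steps, each with $\kappa_*$, move the segment to $I_1,\dots,I_{m_*}$. We arrive at $\mathbf D(iS,R_*,n)$ with $n=n_0/\Pi$, which tends to infinity with $\ell$.

By \eqref{eq:upper}, $\Delta_n\ge-2n^{1-\tau}$ on the whole line $\Im s=S$. After replacing $x$ by $x-R_*v$, we obtain
\[
\frac1n\int_0^T\Delta_n(t+iS)\,dt\ge\frac{\gamma R_*}4-2Tn^{-\tau}.
\]
Since $R_*$ does not depend on $S$, this contradicts \eqref{eq:Herman}.
\end{proof}

\section{Elimination of Double Resonances Using Semialgebraic Sets}

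Let $\cC_\ell(E)=\{x\in\T^d:g_\ell(x,E)\le3\}$. For $d\ge2$ one cannot prevent this set from meeting its translates. We show instead that the intersections behave like sets of codimension two. The first lemma is purely geometric.

\begin{lemma}\label{lem:geom}
There is $C_3=C_3(d)$ such that the following holds for small $\rho$ and $0<\eta\le\rho^{C_3}$. Let $Z\subset[0,2]^d\times\R$ be semialgebraic of degree at most $1/\rho$, and contained in a fixed box. Assume that each section $Z_E\subset\R^d$ satisfies:
\begin{enumerate}
\item[(i)] $Z_E$ contains no cube of side $\eta$;
\item[(ii)] the $\eta^{1/3}$-neighborhood of $Z_E$ contains no flat $(d-1)$-dimensional disk of radius $\rho^{C_3}$.
\end{enumerate}
Let $G$ be the set of $h\in[0,1]^d$ such that $\pi_i(Z_E\cap(Z_E-h))$ contains a cube of side $\rho$ for some $E$ and $i$. Then $\mes(G)\le\rho$.
\end{lemma}

\begin{proof}
Suppose $\mes(G)>\rho$. The exponents $C$ below do not depend on $C_3$. By the pigeonhole principle we may fix $i$, say $i=d$, and a cube $Q\subset\R^{d-1}$ of side $\rho/2$, such that the sets
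\[
G_E=\{h\in[0,1]^d:Q\subset\pi_d(Z_E\cap(Z_E-h))\}
\]
have a union of measure at least $\rho^C$.

By Lemma~\ref{lem:select}, there is a continuous function $E(h)$ on a cube of side $\rho^C$ with $h\in G_{E(h)}$. Let $E$ be a median of this function. A random staircase in the cube meets the level set $\{E(h)=E\}$ with probability at least $1/4$. By \eqref{eq:stair}, some coordinate projection of $G_E$ has measure at least $\rho^C$.

By Lemma~\ref{lem:select} again, $G_E$ contains a hypersurface $h(w)$ which is a graph over that coordinate hyperplane. A third application gives a function $t(u,w)$ on a cube of side $\rho^C$ in $\R^{2d-2}$ such that $p(u,w)=(u,t(u,w))$ satisfies
\[
p(u,w)\in Z_E,\qquad p(u,w)+h(w)\in Z_E .
\]
Both $p$ and $h$ have $C^2$ norm at most $\rho^{-C}$.

Consider a map into $\R^d$ on this cube with such a $C^2$ bound. Suppose its differential has $d$-th singular value $\alpha$ at a point of the concentric cube of half the side. By the inverse function theorem, its image contains a ball of radius $\rho^C\alpha^2$. So by (i), on the smaller cube, the $d$-th singular values for both $p$ and $p+h$ are $O(\epsilon)$. Here and in the rest of the proof, $O(\epsilon)$ means at most $\eta^{1/2}\rho^{-C}$.

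The vectors $\partial_{u_j}p$ span a hyperplane, with singular values at least $1$, and the vectors $\partial_{w_j}p$ are vertical. So the bound for $p$ gives $\partial_wt=O(\epsilon)$. Fix the central value $w_0$, and let $\nu_0$ be the unit normal to $h$ at $w_0$. For each $u$, the bound for $p+h$ provides a unit vector $\nu$ with
\[
\nu\cdot\partial_up(u,w_0)=O(\epsilon),\qquad\nu\cdot\partial_wh(w_0)=O(\epsilon).
\]
Since $h$ is a graph, the second relation gives $\nu=\pm\nu_0+O(\epsilon)$. The first then shows that $\nu_0\cdot p(u,w_0)$ is constant up to $O(\epsilon)$, and that the last coordinate of $\nu_0$ has modulus at least $\rho^C$. Thus $t(\cdot,w_0)$ is within $O(\epsilon)$ of an affine function on a cube of side $\rho^C$. This contradicts (ii) if $C_3$ is large.
\end{proof}

\begin{prop}\label{prop:double}
There are $\beta_1>0$ and $B_1\ge4$, depending only on $a,b,d$, such that for almost every $\omega\in\T^d(a,b)$, all large $\ell$, all $E\in J$ and all $i$,
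\[
\mes\,\pi_i\bigl(\cC_\ell(E)\cap(\cC_\ell(E)-n\omega)\bigr)\le\exp(-\ell^{\beta_1})\qquad\text{for }\ell^{B_1}\le|n|\le\ell^{\log\ell}.
\]
\end{prop}

\begin{proof}
Let $\eta=\exp(-\ell^{\sigma/2})$ and $\rho=\exp(-\ell^{\sigma\beta/8})$, with $\beta$ from Lemma~\ref{lem:descent}. For $\omega\in[0,1]^d$ and $|E|\le\|V\|_\infty+3$, put
\[
Z_{\omega,E}=\{x\in[0,2]^d:\tilde g_\ell(x,E)\le4\}
\]
if this set satisfies (i) and (ii), and put $Z_{\omega,E}=\emptyset$ otherwise. Let $G_\omega$ be the corresponding set from Lemma~\ref{lem:geom}. Then $\{(\omega,h):h\in G_\omega\}$ has degree $\ell^C$ and measure at most $\rho$.

Apply Lemma~\ref{lem:B2} with $q=1$. If $B_1$ is large, then outside a set of frequencies of measure $\ell^{-2}$ we have $n\omega\notin G_\omega\ (\mathrm{mod}\ 1)$ for all $n$ in the stated range. So almost every $\omega$ has this property for all large $\ell$.

Suppose $\omega$ also satisfies Theorem~\ref{thm:C}, and let $E\in J$. The set $\{\tilde g_\ell\le4\}$ satisfies (i) by \eqref{eq:thin}. Its $\eta^{1/3}$-neighborhood lies in $\{g_k\le10\}$ with $k=\lfloor\ell^{\sigma/4}\rfloor$, and $\rho^{C_3}\ge\exp(-k^\beta)$. So it satisfies (ii) by Theorem~\ref{thm:C}. Hence $Z_{\omega,E}$ contains the lift of $\cC_\ell(E)$ to $[0,2]^d$. The projections in the statement thus lie in sets of degree $\ell^C$ containing no cube of side $\rho$. We conclude by \eqref{eq:cube}, with $\beta_1=\sigma\beta/10$.
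\end{proof}

\section{Formation of Intervals: Proofs of Theorems A, B}

From now on $\omega$ satisfies Propositions~\ref{prop:multi} and \ref{prop:double}. We first show that a change of sign of $\theta_N$ at one scale persists at all larger scales. Fix the constants
\[
A_1=\lceil2/\beta_1\rceil,\qquad A=\lceil A_1(B_1+1)+10A_1/\sigma\rceil .
\]

\begin{defi}
Let $K\ge N_1$. A cube $Q$ of side at most $1$ is a \emph{crossing cube for $E$ at scale $K$} if the following two conditions hold.
\begin{enumerate}
\item[(i)] The pair $(x,E)$ is free on $[N_0,K^A]$ for all $x\in Q$.
\item[(ii)] There are a continuous lift $\theta:Q\to\R$ of $\theta_{K^A}(\cdot,E)$ and cubes $Q_\pm\subset Q$ of side $e^{-K}$ such that $\pm\theta\ge e^{-K}$ on $Q_\pm$.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:induction}
Let $N_0$ be large. If $E\in J$ has a crossing cube at some scale $K\ge N_1$, then $E\in\cS_\omega$.
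\end{prop}

\begin{proof}
A crossing cube contains a zero of $\theta$. By Lemma~\ref{lem:free}(b), this gives $\min_xg_{K^A/8}(x,E)=1$. So by \eqref{eq:Johnson} it suffices to construct, from a crossing cube at scale $K$, one at a scale $K'\ge K^2$. Put
\[
\ell=K^{A_1},\qquad\ell'=\lceil\ell^{3/\sigma}\rceil,\qquad\epsilon=e^{-C_1\ell'},\qquad K'=(\ell')^3 .
\]

Take a random staircase from $Q_-$ to $Q_+$. We claim that with positive probability it has both of the following properties.
\begin{enumerate}
\item[(1)] It avoids $(\cC_\ell(E)-m\omega)\cap(\cC_\ell(E)-n\omega)$ for all $|m|\le N_1$ and $K^A\le|n|\le(K')^A$.
\item[(2)] Its length inside $\bigcup_{|m|\le N_1}(\cC_{\ell'}(E)-m\omega)$ is at most $e^{-\ell^2}$.
\end{enumerate}
Indeed, by \eqref{eq:stair} and Proposition~\ref{prop:double}, (1) fails with probability at most $K^Ce^{dK-K^2}$. By \eqref{eq:stair} and \eqref{eq:thin}, (2) fails with probability at most $K^Ce^{dK+\ell^2-\ell^3}$. Fix a staircase with both properties.

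It contains an arc on which $|\theta|\le\epsilon$, with endpoints $p_\pm$ where $\theta=\pm\epsilon$. By Lemma~\ref{lem:free}(b), this arc lies in the set in (2). So it is contained in a cube $Q'\subset Q$ of side $e^{-\ell^2}$.

Since $\cC_{\ell'}\subset\cC_\ell$, we have $p_++m\omega\in\cC_\ell(E)$ for some $|m|\le N_1$. By (1), $g_\ell(p_++n\omega,E)>3$ for $K^A\le|n|\le(K')^A$. Hence $g_\ell(x+n\omega,E)>2$ for these $n$ and all $x\in Q'$. As $|n|^{1/4}\ge\ell$, all points of $Q'$ are free on $[N_0,(K')^A]$.

By \eqref{eq:cont} with $m=K^A/4$, the angle $\theta_{(K')^A}$ has a lift on $Q'$ within $\epsilon/4$ of $\theta$. By \eqref{eq:cont} with $m=(C_1\ell')^2$, $\theta$ varies by at most $\epsilon/4$ on cubes of side $e^{-K'}$. So we may take for $Q'_\pm$ cubes of this side with $p_\pm\in Q'_\pm\subset Q'$.
\end{proof}

To start the induction we use monotonicity in the energy.

\begin{lemma}\label{lem:monotone}
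Let $N\ge N_0^{14}$ and $E_2-E_1\ge\exp(-N_0^6)$. Suppose $(x,E)$ is free on $[N_0,N]$ for all $E\in[E_1,E_2]\subset J$. Then every continuous lift $\theta$ of $\theta_N(x,\cdot)$ satisfies $\theta(E_2)-\theta(E_1)\ge c(E_2-E_1)$.
\end{lemma}

\begin{proof}
By subdividing, we may assume that $\eta=E_2-E_1$ is within a factor $2$ of $\exp(-N_0^6)$. Let $\psi_1,\psi_2$ be the solutions at the two energies with initial data $(\psi_j(1),\psi_j(0))=u_N^+(x,E_j)$. By \eqref{eq:cont} with $m=N_0^5$, we can choose the signs so that these data differ by at most $\exp(-N_0^{5/2})$.

It follows that $\sum_{n=1}^{N_1}|\psi_1(n)||\psi_1(n)-\psi_2(n)|=o(1)$ as $N_0\to\infty$. For $N_1\le n\le N/4$, both solutions are at most $e^{-\sqrt n}$ in modulus. Hence
\[
\sum_{n=1}^{N/4}\psi_1(n)\psi_2(n)\ge\psi_1(1)^2+\psi_1(2)^2-o(1)\ge c .
\]
Green's identity now gives
\[
\det\bigl(u_N^+(x,E_1),u_N^+(x,E_2)\bigr)=-\eta\sum_{n=1}^{N/4}\psi_1(n)\psi_2(n)+O(e^{-\sqrt N})\le-c\eta .
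\]
On the left half-line the same computation gives the opposite sign. By \eqref{eq:cont}, both directions move only slightly over $[E_1,E_2]$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:three}
There is $\delta_1>0$ with the following property. Let $[E',E'']\subset J$ have length $0<\delta\le\delta_1$, and suppose $\cS_\omega$ meets $[E'+\delta/4,E''-\delta/4]$. Then $E'\in\cS_\omega$ or $E''\in\cS_\omega$.
\end{prop}

\begin{proof}
Take $E\in\cS_\omega\cap[E'+\delta/4,E''-\delta/4]$. By \eqref{eq:Johnson} there is $x_0$ with $g_\ell(x_0,E)=1$ for all $\ell$. Put
\[
\ell_1=\Bigl\lfloor\frac{\log(1/\delta)}{2C_1}\Bigr\rfloor,\qquad\ell_0=\lfloor\ell_1^{\sigma/2}\rfloor .
\]

Apply Proposition~\ref{prop:multi} to $x_0$ at the scale $\ell_0$, with $P=q$ and a fixed $B\ge\max(B_0,7A,4/\sigma)$. Let $N_0=T_i$, where $i$ is a good index. Then $\log(1/\delta)\le N_0\le\ell_0^C$. Set $K=N_0^7$ and $N=K^A$. By \eqref{eq:def}, $g_{\ell_0}(x_0+m\omega,E)>10$ for $N_0\le|m|\le N$. Let $Q$ be the cube of side $e^{-2C_1\ell_0}$ centered at $x_0$. Then every point of $Q\times[E',E'']$ is free on $[N_0,N]$.

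Let $u$ be a unit vector realizing $g_N(x_0,E)=1$. Computing determinants at the times $\pm N/4$ gives $|\det(u,u_N^\pm(x_0,E))|\le e^{-\sqrt N/2}$. So $\theta_N$ has a continuous lift $\theta$ on $Q\times[E',E'']$ with $|\theta(x_0,E)|\le Ce^{-\sqrt N/2}$. Put $\epsilon=e^{-C_1N_1}$. Since $\delta\ge e^{-N_0}$, Lemma~\ref{lem:monotone} gives
\begin{equation}\label{eq:signs}
\theta(x_0,E')\le-\epsilon,\qquad\theta(x_0,E'')\ge\epsilon .
\end{equation}

By \eqref{eq:thin}, the set $\bigcup_{|m|\le N_1}(\cC_{\ell_1}(E)-m\omega)$ has measure at most $\ell_0^C\exp(-\ell_0^2)$, which is less than $\mes(Q)$. Choose $x_1\in Q$ outside it. For all $\tilde E\in[E',E'']$ and $|m|\le N_1$, we then have
\[
g_{N_1}(x_1+m\omega,\tilde E)\ge g_{\ell_1}(x_1+m\omega,\tilde E)>2 .
\]
By Lemma~\ref{lem:free}(b), $|\theta(x_1,\cdot)|\ge\epsilon$ on $[E',E'']$, so this function has constant sign.

Comparing with \eqref{eq:signs}, we see that at one of the energies $E',E''$ the values of $\theta$ at $x_0$ and $x_1$ have opposite signs and modulus at least $\epsilon$. By \eqref{eq:cont} with $m=(C_1N_1)^2$, $\theta$ varies by at most $\epsilon/2$ on cubes of side $e^{-K}$. Hence $Q$ is a crossing cube at scale $K$ for that energy, and Proposition~\ref{prop:induction} applies.
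\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Since $\gamma$ is arbitrary, it suffices to consider $E\in\cS_\omega$ with $L(\omega,E)\ge4\gamma$. These energies form a compact set, on which $L$ is continuous. So there is $\delta_2\le\delta_1$ such that the $\delta_2$-neighborhood of this set lies in $J$.

Suppose the component of such an $E$ has length less than $\delta_2/2$. Then there are $E'<E<E''$ with $E',E''\notin\cS_\omega$ and $\delta=E''-E'<\delta_2$. By symmetry, we may assume $E-E'\le\delta/2$. Put $E_j=E'+2^j(E-E')$.

If $E_j\in\cS_\omega$ and $E_{j+1}\le E''$, then Proposition~\ref{prop:three}, applied to $[E',E_{j+1}]$, gives $E_{j+1}\in\cS_\omega$. So the first $E_j$ with $E_j-E'\ge\delta/4$ belongs to $\cS_\omega$. It also satisfies $E_j-E'\le\delta/2$. This contradicts Proposition~\ref{prop:three} for $[E',E'']$. We may therefore take $\delta_0=\delta_2/2$.

If $L>0$ on the compact set $\cS_\omega$, then it has a positive lower bound there by continuity. This gives the last assertion.
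\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We recall Herman's bound \cite{Her}. Choose $v$ so that the vertex $k$ is the unique minimizer of $k'\cdot v$ over $k'\in\cK$, and put $\mu=-k\cdot v>0$. As in the monomial case of Lemma~\ref{lem:Herman}, $L(Sv,E)-2\pi\mu S$ tends to $\log|\hat V(k)|$ as $S\to+\infty$. This function is convex in $S$, so it is non-increasing. Hence $L(\omega,E)\ge\log|\hat V(k)|>0$ for all $E$, and Theorem~\ref{thm:A} applies. In the example, $k=(1,0,\dots,0)$ is a vertex and $\hat V(k)=\lambda_1/2$.
\end{proof}

\end{document}
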